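\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,linktocpage]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{cox}[thmx]{Corollary}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\Ra}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Hi}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathscr D}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
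\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\ssub}{\subset\joinrel\subset}
\numberwithin{equation}{section}

\title{Free field realizations of conformal nets\\ and unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\maketitle

\begin{abstract}
We prove that every conformal net embeds in the tensor product of finitely many $U(1)$-current nets and one completely rational net. The embedding preserves the stress tensor up to the derivative of a current, and it is conformal when the net is strongly additive. It follows that strongly additive nets have rational central charge, that a net which is not completely rational has irreducible sectors of every sufficiently large real lowest weight, and that every simple unitary strongly local vertex operator algebra has a free field realization. The currents are produced by ground states that break dilation symmetry.
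\end{abstract}

\tableofcontents

\section*{Introduction}

Unitary vertex operator algebras (VOAs) and conformal nets are two descriptions of unitary chiral conformal field theory. Much of their comparison has now been carried out. In \cite{Gui19a,Gui19b}, Gui used conformal nets to prove that the modular tensor category of a unitary rational VOA is unitary, under hypotheses on energy bounds. The preprint \cite{OAI26} removes these hypotheses and identifies the category with that of a completely rational net. In the other direction, Henriques and Tener showed that every conformal net, rational or not, comes from a strongly local unitary VOA \cite{HT25,HT26a,HT26b}.

Far less is known about the theories themselves once rationality is dropped. The familiar irrational examples are free bosons, fixed points under infinite compact groups, and Virasoro or $W$-algebras with a continuous central charge. Each is studied by placing it inside a product of free bosons and a rational theory. We prove that this can be done for every conformal net. No finite generation, modularity or rigidity is assumed.

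\subsubsection*{Main results}

All conformal nets in this paper are diffeomorphism covariant. We identify $S^1\setminus\{-1\}$ with $\R$, write $T_\A$ for the stress tensor of a net $\A$, and let $\U$ be the net generated by a $U(1)$-current $j$.

A \textbf{realization} of $\A$ in a conformal net $\B$ is a family of normal unital $*$-homomorphisms $\iota:\A(I)\to\B(I)$, indexed by the bounded intervals of $\R$ and compatible with inclusions, which preserves the vacuum states and intertwines translations and dilations. It is \textbf{conformal} if it extends to an isomorphism of $\A$ onto a M\"obius covariant subnet of $\B$ and sends $T_\A$ to $T_\B$.

\begin{thmx}\label{thmA}
Let $\A$ be a conformal net with central charge $c$. There exist an integer $r\geq0$, a real number $\kappa\geq0$, a completely rational conformal net $\Ra$ (possibly trivial), and a realization $\iota$ of $\A$ in
\[
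\B=\U^{\otimes r}\otimes\Ra
\]
such that, with $j$ the current of the first copy of $\U$,
\[
\iota\big(T_\A(f)\big)=T_\B(f)-\kappa j(f'),\qquad c=r+12\kappa^2+c_\Ra .
\]
These data can be chosen so that:\\
(a) $r=0$ if and only if $\A$ is completely rational;\\
(b) $\kappa=0$ if and only if $\A$ is strongly additive, and in that case $\iota$ is conformal.
\end{thmx}

The background charge $\kappa$ comes from the \emph{dual net} $\A^d(a,b)=\A(a,\infty)\cap\A(b,\infty)'$, which coincides with $\A$ exactly when $\A$ is strongly additive. The next theorem says that strong additivity can fail in only one way.

\begin{thmx}\label{thmB}
The dual net of a conformal net $\A$ is a strongly additive conformal net. If $\A$ is not strongly additive, then $\A^d=\U\otimes\C$ for a strongly additive conformal net $\C$, and for some $\kappa>0$,
\[
T_\A(f)=T_{\A^d}(f)-\kappa j(f'),\qquad c=1+12\kappa^2+c_\C .
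\]
\end{thmx}

We draw three consequences.

\begin{cox}\label{corC}
Every strongly additive conformal net is a conformal subnet of a completely rational net. Its central charge is a rational number.
\end{cox}

\begin{cox}\label{corD}
If $\A$ is not completely rational, then it has an irreducible sector of lowest weight $h$ for every real $h\geq\kappa^2/2$. Hence a conformal net is completely rational as soon as it has only countably many irreducible sectors, or their lowest weights are bounded.
\end{cox}

\begin{cox}\label{corE}
Let $V$ be a simple unitary strongly local VOA. There is an injective grading-preserving homomorphism of vertex algebras
\[
\phi:V\to M(1)^{\otimes r}\otimes W,\qquad \phi(\nu)=\nu+i\kappa L_{-1}\alpha .
\]
Here $\nu$ denotes the conformal vector on each side, $M(1)$ is the Heisenberg VOA with generator $\alpha$, and $W$ is a simple unitary strongly local VOA whose net is completely rational. If the net of $V$ is strongly additive, then $\kappa=0$ and $\phi$ is an isometry.
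\end{cox}

\subsubsection*{Ground states and currents}

The proof removes one free boson at a time. Each step has two halves.

First, a strongly additive net which is not completely rational has a translation invariant ground state of positive energy density. To find it, we add to the conformal Hamiltonian a bounded operator $y$ that commutes with $\A(I)$, and we stretch the interval $I$. By diffeomorphism covariance, the ground state energy depends only on the length of $I$, and its rate of decrease is the energy density in $I$. If this rate obeys a bound independent of $y$, the two-interval inclusion has finite index. If it does not, we magnify $I$ and pass to a limit. The limit is locally normal because states with bounded local energy form a locally compact family, which we prove with a Dirichlet form inequality.

Second, in such a ground state the half-line algebras generate a M\"obius covariant net $\B$. The dilations of $\B$ come from modular theory and do not preserve $\A$. Under the M\"obius group of $\B$ the stress tensor splits as
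\[
T=S+K'+J+\lambda ,
\]
where $\lambda$ is the energy density, $S$ has weight $2$, and $J,K$ have weight $1$. We show that $S$ is a stress tensor for $\B$. The field $J$ is the Goldstone current of the broken dilation symmetry. It is non-zero when $\lambda>0$, and its zero mode vanishes. So $\B=\U\otimes\C$, and the central charge of $\C$ is at most $c-1$. Applied to the vacuum state, the same analysis gives theorem \ref{thmB}.

\subsubsection*{Relation to earlier work}

Buchholz and Schulz-Mirbach \cite{BSM90} proved that the Virasoro nets with $c>1$ are not strongly additive, and studied them by adding the derivative of a current to the Sugawara tensor. Theorem \ref{thmB} shows that their example is typical. The M\"obius covariance of dual nets is due to Guido, Longo and Wiesbrock \cite{GLW98}. Tanimoto \cite{Tan18} constructed ground states on the $U(1)$-current and Virasoro nets, and observed that they give M\"obius covariant nets by this construction. Longo and Xu \cite{LX04} proved that a split conformal net which is not completely rational has either uncountably many irreducible sectors or one without a conjugate. Corollary \ref{corD} shows that the first alternative always holds.

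Some ideas come from elsewhere. Lemma \ref{dirichlet} is the Beurling--Deny inequality for Markov semigroups on a standard form \cite{Cip97}. Lowering the energy by changing a purification is an idea of Ceyhan and Faulkner \cite{CF20}. The general picture resembles the free field realizations that Beem, Meneghelli and Rastelli \cite{BMR19} obtained, for certain non-unitary VOAs, from the Higgs branch of a four-dimensional theory.

\subsubsection*{Outline of this paper}

Chapter 1 collects facts about stress tensors and currents. Chapter 2 proves the compactness theorem. Ground states are constructed in chapter 3, and their nets are analyzed in chapter 4, where theorem \ref{thmB} is proved. Chapter 5 contains the proofs of theorem \ref{thmA} and the corollaries.

\subsubsection*{Conventions and Notations}

Inner products $\langle\cdot|\cdot\rangle$ are antilinear in the second variable. Test functions are real, and $\widehat f(p)=\int f(x)e^{ipx}dx$. The angle $\theta$ and the line coordinate $x$ are related by $x=\tan(\theta/2)$.\\

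\noindent
$I^c$: the interior of the complement of the interval $I$ in $S^1$.\\
$I\ssub I_1$: the closure of $I$ is contained in $I_1$.\\
$\D(A)$: the domain of $A$.\\
$\Hi_0,\Omega,\omega_0$: the vacuum Hilbert space, vector and state of $\A$.\\
$\Hi^\infty=\bigcap_k\D(L_0^k)$: the smooth vectors.\\
$P$: the generator of translations of $\R$.\\
$\mathfrak A$: the $C^*$-algebra generated by the $\A(I)$ with $I\subset\R$ bounded.\\
$\tau_t$: the translation automorphisms of $\mathfrak A$.

\section{Stress tensors and currents}

\subsection{Conformal nets}

We use the definition of a conformal net in \cite[section 4.1]{Gui19b}. A \textbf{M\"obius net} satisfies the same axioms with the M\"obius group in place of the diffeomorphism group. Hilbert spaces are separable. Every M\"obius net satisfies additivity, Haag duality, the Reeh--Schlieder theorem and the Bisognano--Wichmann theorem, and $\bigcap_{I\ni z}\A(I)=\mathbb C$ for $z\in S^1$. The local algebras of a non-trivial net are type III factors. See \cite{GF93,FJ96}. We also need two deeper results.

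\begin{thm}\label{input}
Let $\A$ be a conformal net.\\
(a) {\rm\cite{MTW18}} $\A$ is split. In particular, its local algebras are injective, and $\A(I_1)\vee\A(I_2)$ is naturally isomorphic to $\A(I_1)\otimes\A(I_2)$ when $I_1,I_2$ have disjoint closures.\\
(b) {\rm\cite[theorem B]{HT26a}} The eigenspaces of $L_0$ in $\Hi_0$ are finite dimensional.
\end{thm}

The net is \textbf{strongly additive} if $\A(I_1)\vee\A(I_2)=\A(I)$ whenever $I_1,I_2$ arise by removing a point from $I$. It is \textbf{completely rational} if, in addition, the inclusion
\[
\A(I_1)\vee\A(I_3)\subset\big(\A(I_2)\vee\A(I_4)\big)'
\]
has finite index for a division of $S^1$ into four consecutive intervals \cite{KLM01}. The trivial net counts as completely rational. From now until chapter 5, $\A$ is a non-trivial conformal net.

We recall the properties of its stress tensor $T$ from \cite{GW85,BSM90,Car04,FH05}. In either coordinate, $\theta$ or $x$, we identify a function $f$ with the vector field $f\partial$. The operator $T(f)$ is self-adjoint, and $e^{itT(f)}$ implements the flow of $f$. It is affiliated with $\A(I)$ if $\supp f\subset I$. The map $f\mapsto T(f)(L_0+1)^{-1}$ is linear and norm continuous, and every core for $L_0$ is a core for $T(f)$. The additive normalization depends on the coordinate: $T(1)=L_0-c/24$ in the angle, and $T(1)=P$ on the line. The unitaries $U(\gamma)$ preserve $\D(L_0)$ and $\Hi_0^\infty$, and
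\begin{equation}\label{transf}
U(\gamma)T(f)U(\gamma)^*=T(\gamma_*f)-\frac c{24\pi}\int f\,\{\gamma,x\}\,dx,
\end{equation}
where $\{\gamma,x\}$ is the Schwarzian derivative in the chosen coordinate. The same formula, with $\gamma$ the change of coordinates, relates the two normalizations.

We keep the symbol $T(f)$ for its image under a normal representation of $\A(I)$.

\begin{lm}\label{linear}
In a normal representation of $\A(I)$ on a separable Hilbert space, let $\eta$ lie in $\D(T(f))$ for all $f\in C_c^\infty(I)$. Then $f\mapsto T(f)\eta$ is linear and continuous, and the relation
\begin{equation}\label{vir}
i[T(f),T(g)]=T(f'g-fg')-\frac c{24\pi}\int f'''g
\end{equation}
holds for the expectation values in $\eta$.
\end{lm}

\begin{proof}
Since $\A(I)$ is a type III factor, we may assume that the representation is the defining one. For $\zeta\in\Hi_0^\infty$, the number $\langle T(f)\eta|\zeta\rangle=\langle\eta|T(f)\zeta\rangle$ is linear and continuous in $f$. This gives linearity, and continuity follows from the closed graph theorem. By \eqref{transf}, $e^{itT(f)}T(g)e^{-itT(f)}=T(g_t)+c_t$ with $g_t$ and $c_t$ smooth in $t$. Differentiating $\langle e^{-itT(f)}\eta|T(g)\eta\rangle=\langle(T(g_t)+c_t)\eta|e^{itT(f)}\eta\rangle$ at $t=0$ gives \eqref{vir}.
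\end{proof}

\subsection{Energy inequalities}

For a strictly positive vector field $g$ on $S^1$, put
\[
\widehat T(g)=T(g)+\frac c{48\pi}\int\frac{g'^2}g\,d\theta .
\]
An integration by parts gives $\int(\gamma_*g)'^2/\gamma_*g=\int g'^2/g-2\int g\,\{\gamma,\theta\}$. So \eqref{transf} becomes
\begin{equation}\label{cov}
U(\gamma)\widehat T(g)U(\gamma)^*=\widehat T(\gamma_*g).
\end{equation}
Thus $\widehat T(g)$ is conjugate to a positive multiple of $L_0-c/24$. It has domain $\D(L_0)$ and compact resolvent.

A unit vector $\xi\in\Hi_0^\infty$ has a smooth energy density $e_\xi$, defined by $\langle T(f)\xi|\xi\rangle=\int fe_\xi$. On the line, $e_\xi(x)=O(x^{-4})$. From \eqref{cov} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{qei}
\int k\,e_\xi\,d\theta\geq-\frac c{12\pi}\int(\sqrt k)'^2d\theta-\frac c{48\pi}\int k\,d\theta
\end{equation}
for smooth $k>0$. By approximation this holds for every $k\geq0$ with Lipschitz square root. In particular, $T(\eta^2)$ is bounded below for smooth $\eta$. These are the inequalities of Fewster and Hollands \cite{FH05}. Their version on the line gives, for $f\in C_c^\infty(\R)$ with $f>-1$,
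\begin{equation}\label{qeiline}
P+T(f)\geq-\frac c{48\pi}\int\frac{f'^2}{1+f}\,dx\qquad\text{on }\Hi_0^\infty .
\end{equation}

Form bounds are converted into operator bounds by Nelson's commutator theorem.

\begin{thm}[{\cite[theorem X.36]{RS75}}]\label{nelson}
Let $N\geq1$ be self-adjoint, and let $A$ be a symmetric form on $\D(N^{1/2})$. Suppose that $\pm A\leq aN$ and $\pm i[N,A]\leq aN$ as forms. Then $A$ is the form of an operator on $\D(N)$ satisfying $\|A\xi\|\leq Ca\|N\xi\|$, with $C$ universal. This operator is essentially self-adjoint on every core for $N$.
\end{thm}

\subsection{Fields of weight one and two}

The net $\U$ has central charge $1$ \cite{BMT88}. We normalize its current so that
\begin{equation}\label{cur}
i[j(f),j(g)]=\frac1{2\pi}\int f'g,\qquad i[T(f),j(g)]=-j(fg'),\qquad \|j(f)\Omega\|^2=\frac1{4\pi^2}\int_0^\infty|\widehat f|^2p\,dp .
\end{equation}
For $a\in\R$, let $\beta_a$ be the automorphism that acts on $\U(I)$, for bounded $I$, as $\Ad e^{ij(\varphi)}$, where $\varphi\in C_c^\infty(\R)$ and $\varphi'=2\pi a$ on $I$. It commutes with translations, and
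\begin{equation}\label{shift}
\beta_a(j(f))=j(f)+a\int f,\qquad \beta_a(T_\U(f))=T_\U(f)+2\pi a\,j(f)+\pi a^2\int f .
\end{equation}

Let $\mathscr T_n$ be the space of smooth functions on $\R$ for which $x^{2n-2}f(-1/x)$ extends smoothly to $0$. Supports are taken in $S^1$, and the M\"obius group acts by $(gf)(gx)=g'(x)^{n-1}f(x)$. So $\mathscr T_1$ consists of the functions on $S^1$, and $\mathscr T_2$ of the vector fields.

\begin{df}\label{field}
A \textbf{field of weight $n$} of a M\"obius net $\B$ is a linear map $f\mapsto A(f)$ from $\mathscr T_n$ to symmetric operators on $\D(L_0)$ such that:\\
(i) $f\mapsto A(f)(L_0+1)^{-1}$ is norm continuous;\\
(ii) $U(g)A(f)U(g)^*=A(gf)$ for each M\"obius transformation $g$;\\
(iii) the closure of $A(f)$ is affiliated with $\B(I)$ if $\supp f\subset I$.
\end{df}

By (i) and (ii), $i[L_0,A(f)]$ is again of the form $A(f_1)$. Hence any finite sum of smeared fields preserves $\Hi^\infty$ and is essentially self-adjoint on every core for $L_0$, by theorem \ref{nelson}. Its unitary group also preserves $\Hi^\infty$ \cite[proposition 2.1]{TL99}. Trotter's formula therefore applies to such sums.

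\begin{pp}\label{fields}
Let $\B$ be a M\"obius net.\\
(a) If $S$ is a field of weight $2$ with $S(1)=P$, then $\B$ is a conformal net with stress tensor $S$.\\
(b) Let $\B$ be a conformal net, and let $j$ be a field of weight $1$ satisfying the last equation of \eqref{cur}. Then all of \eqref{cur} holds. The unitaries $e^{itj(1)}$ fix $\Omega$, commute with the M\"obius group and normalize each $\B(I)$.\\
(c) If moreover $j(1)=0$, then $\B=\U\otimes\C$, where $j$ generates $\U$ and $\C$ is a conformal net of central charge $c_\B-1$. If $\B$ is strongly additive, so is $\C$.
\end{pp}

\begin{proof}
The Fourier modes of fields act on the span of the eigenvectors of $L_0$. They generate a unitary M\"obius vertex algebra \cite{RTT22}, in which commutators can be computed.

(a) By covariance, $S(f)$ is the M\"obius generator for every polynomial $f$ of degree at most $2$. By the L\"uscher--Mack theorem \cite{FST89}, $S$ is a Virasoro field. It generates a Virasoro subnet whose algebras together contain the M\"obius representation of $\B$. Such an extension of a Virasoro net is diffeomorphism covariant \cite[section 3]{Car04}.

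(b) A quasi-primary vector of weight $1$ is primary, and its zero-th product with itself vanishes by skew symmetry. This gives \eqref{cur}. The constant function is M\"obius invariant and $j(1)\Omega=0$. If $I\ssub I_1$ and $h\in C_c^\infty(I_1)$ equals $1$ near $\overline I$, then $e^{itj(1)}=e^{itj(h)}e^{itj(1-h)}$ conjugates $\B(I)$ into $\B(I_1)$. Now shrink $I_1$ to $I$.

(c) A positive energy representation of the Heisenberg algebra with vanishing zero mode is a multiple of the Fock module. So $\Hi=\Hi_\U\otimes\Hi'$, and by locality and Haag duality,
\[
\U(I)\otimes1\subset\B(I)\subset\U(I)\otimes B(\Hi').
\]
Since $\U(I)$ is a factor, the splitting theorem of Ge and Kadison \cite{GK96} gives $\B(I)=\U(I)\otimes\C(I)$. By \eqref{cur}, $T_\B-T_\U$ is a Virasoro field of central charge $c_\B-1$ commuting with $j$. So the projective representation of the diffeomorphism group is also a tensor product. All the axioms, and strong additivity, now pass from $\B$ to $\C$.
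\end{proof}

\section{States with bounded local energy}

This chapter proves the following compactness theorem.

\begin{thm}\label{compact}
Let $I\ssub I_1$, and let $\eta\in C_c^\infty(I_1)$ have no zero on $\overline I$. Fix $E\in\R$. The restrictions to $\A(I)$ of the normal states $\varphi$ of $\A(I_1)$ with $\varphi(T(\eta^2))\leq E$ form a relatively norm compact set.
\end{thm}

Here $\varphi(T(\eta^2))$ is the mean of the spectral distribution of the semibounded operator $T(\eta^2)$. The hypothesis says nothing about the energy outside $I_1$. We will show that the canonical purification of $\varphi|_{\A(I)}$ nevertheless has bounded total energy.

\subsection{The canonical purification}

Let $\M=\A(\R_+)$, with modular operator $\Delta$ and natural cone $\mathcal P=\overline{\Delta^{1/4}\M_+\Omega}$. For $\xi\in\Hi_0$, let $\xi^\natural\in\mathcal P$ be the vector inducing the same functional on $\M$ as $\xi$. The map $\xi\mapsto\xi^\natural$ is continuous.

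\begin{lm}\label{dirichlet}
For $\xi\in\D(P^{1/2})$ we have $\|P^{1/2}\xi^\natural\|^2\leq2\|P^{1/2}\xi\|^2$.
\end{lm}

\begin{proof}
By the Bisognano--Wichmann theorem, $\Delta^{is}e^{itP}\Delta^{-is}=\exp(ie^{-2\pi s}tP)$. Continue analytically to $s=-i/4$. For $t\geq0$ and $m\in\M$ we obtain
\[
e^{-tP}\Delta^{1/4}m\Omega=\Delta^{1/4}\,e^{itP}me^{-itP}\,\Omega .
\]
Since $\Ad e^{itP}$ is an endomorphism of $\M$, the operator $e^{-tP}$, applied entrywise, preserves the natural cone of $\M\otimes M_2(\mathbb C)$.

Identify $\Hi_0$ with Haagerup's space $L^2(\M)$. Then $\xi\mapsto\xi^*$ is the modular conjugation, which commutes with $P$, and $\xi^\natural=|\xi^*|$. The two matrices
\[
X_\pm=\begin{pmatrix}|\xi^*|&\pm\xi\\ \pm\xi^*&|\xi|\end{pmatrix}
\]
are positive. As the cone is self-dual, $\langle e^{-tP}X_+|X_-\rangle\geq0$. Therefore
\[
2\langle e^{-tP}\xi|\xi\rangle\leq\langle e^{-tP}\xi^\natural|\xi^\natural\rangle+\big\langle e^{-tP}|\xi|\,\big|\,|\xi|\big\rangle\leq\langle e^{-tP}\xi^\natural|\xi^\natural\rangle+\|\xi\|^2 .
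\]
Since $\|\xi^\natural\|=\|\xi\|$, this says $\langle(1-e^{-tP})\xi^\natural|\xi^\natural\rangle\leq2\langle(1-e^{-tP})\xi|\xi\rangle$. Divide by $t$ and let $t\to0$.
\end{proof}

\begin{lm}\label{localize}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $\R_+$ and to $0$ near $-\infty$. For every unit vector $\xi\in\Hi_0^\infty$,
\[
\|P^{1/2}\xi^\natural\|^2\leq2\int\chi^2e_\xi\,dx+\frac c{6\pi}\int\chi'^2dx .
\]
\end{lm}

\begin{proof}
Let $G>0$ be smooth, with $G-1$ compactly supported in $(-\infty,0]$ and $\int(1-G^{-2})=0$. Then $\gamma(x)=\int_0^xG^{-2}$ is a diffeomorphism supported in $(-\infty,0]$, and $\gamma_*(G^2\partial_x)=\partial_x$. Since $U(\gamma)$ commutes with $\M$, we have $(U(\gamma)\xi)^\natural=\xi^\natural$. Lemma \ref{dirichlet} and \eqref{transf} give
\[
\tfrac12\|P^{1/2}\xi^\natural\|^2\leq\langle PU(\gamma)\xi|U(\gamma)\xi\rangle=\int G^2e_\xi+\frac c{12\pi}\int G'^2 .
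\]
Take $G=\varepsilon+(1-\varepsilon)\chi$ on $[-L,\infty)$. To the left of $-L$, let $G$ climb to $2$ over an interval of length $L$, stay at $2$ for a while, and return to $1$ over another interval of length $L$, with slopes $O(1/L)$. For small $\varepsilon$ and large $L$, the length of the plateau can be chosen to make $\int(1-G^{-2})$ vanish. Now let $\varepsilon\to0$ and $L\to\infty$, using that $e_\xi$ is integrable.
\end{proof}

\subsection{Proof of theorem \ref{compact}}

By M\"obius covariance we may assume $I=\R_+$. Choose $\chi$ as in lemma \ref{localize}, such that $\eta$ has no zero on the closure of $\supp\chi$ in $S^1$. In the angle coordinate, the vector field $\chi^2\partial_x$ is $\psi^2\partial_\theta$ with $\psi=\sqrt2\,\chi\cos(\theta/2)$, a Lipschitz function on $S^1$. For large $C$, the function $k=C\eta^2-\psi^2$ is non-negative and has a Lipschitz square root. By \eqref{qei} and lemma \ref{localize}, there are constants $C_1,C_2>0$ with
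\[
\|P^{1/2}\xi^\natural\|^2\leq C_1\langle T(\eta^2)\xi|\xi\rangle+C_2
\]
for all smooth unit vectors $\xi$.

The same bound holds for the special conformal generator $P^\vee=T(x^2)$. Indeed, rotation by $\pi$ turns $(\R_+,P^\vee)$ into $(\R_-,P)$, and both lemmas hold for $\R_-$ after reversing signs. The sum $P+P^\vee$ equals $2L_0$ on a core for $L_0$, so $2L_0$ is the form sum of $P$ and $P^\vee$. After enlarging the constants,
\begin{equation}\label{purif}
\|L_0^{1/2}\xi^\natural\|^2\leq C_1\langle T(\eta^2)\xi|\xi\rangle+C_2 .
\end{equation}
Smooth vectors are a core for $T(\eta^2)$, and the left side is lower semicontinuous in $\xi$. Hence \eqref{purif} holds for all unit vectors in the form domain of $T(\eta^2)$.

Every normal state of $\A(I_1)$ is induced by a vector of $\Hi_0$. So each state in the theorem is induced on $\A(I)$ by a unit vector of a fixed set $\{\zeta:\|L_0^{1/2}\zeta\|\leq C_3\}$. These unit vectors form a compact set by theorem \ref{input}(b). \qed

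\section{Ground states of irrational nets}

\subsection{Ground states of positive density}

For $\lambda\geq0$ and $f\in C_c^\infty(\R)$ with $f>-1$, put
\[
E_\lambda(f)=\int\Big(\lambda\frac f{1+f}-\frac c{48\pi}\frac{f'^2}{1+f}\Big)dx .
\]

\begin{df}
Let $\omega$ be a locally normal translation invariant state of $\mathfrak A$, with GNS representation $(\pi,\Hi,\Omega)$ and translation generator $P$, normalized by $P\Omega=0$. We call $\omega$ a \textbf{ground state of density $\lambda$} if $\D(P)\subset\D(T(f))$ for all $f\in C_c^\infty(\R)$, and
\begin{equation}\label{H}
P+T(f)\geq E_\lambda(f)\qquad(f>-1).
\end{equation}
It is \textbf{ergodic} if $\ker P=\mathbb C\Omega$.
\end{df}

Taking $f=0$ gives $P\geq0$. Replacing $f$ by $\pm\varepsilon f$ and letting $\varepsilon\to0$ gives
\begin{equation}\label{density}
\langle T(f)\Omega|\Omega\rangle=\lambda\int f .
\end{equation}
By \eqref{qeiline} and theorem \ref{nelson}, the vacuum is an ergodic ground state of density $0$.

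\begin{lm}\label{limit}
Let $\ell_n\to\infty$. For each $n$, suppose given a normal representation of $\A(-\ell_n,\ell_n)$ on a separable Hilbert space, a self-adjoint operator $H_n\geq0$ and a unit vector $\xi_n\in\ker H_n$. Assume:\\
(a) $\Ad e^{itH_n}$ acts as $\tau_t$ on $\A(I)$ as long as $I+s\ssub(-\ell_n,\ell_n)$ for all $s$ between $0$ and $t$;\\
(b) $\D(H_n)\subset\D(T(f))$ for $f\in C_c^\infty(-\ell_n,\ell_n)$;\\
(c) for each $f\in C_c^\infty(\R)$ with $f>-1$, we have $H_n+T(f)\geq E_1(f)-o(1)$ as $n\to\infty$.\\
Then a subsequence of the states $\omega_n=\langle\,\cdot\,\xi_n|\xi_n\rangle$ converges, in norm on each local algebra, to a ground state of density $1$.
\end{lm}

\begin{proof}
Applying (c) to $\pm\varepsilon f$ gives $\pm T(f)\leq C_f(H_n+1)$ for large $n$. By (a) and lemma \ref{linear}, $i[H_n,T(f)]=-T(f')$ as forms. So theorem \ref{nelson} gives
\begin{equation}\label{opbound}
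\|T(f)\eta\|\leq C'_f\|(H_n+1)\eta\|
\end{equation}
with $C'_f$ independent of $n$. In particular $\omega_n(T(f))$ is bounded for each $f$. By theorem \ref{compact} and a diagonal argument, a subsequence converges locally in norm to a state $\omega$. This state is locally normal, and it is translation invariant by (a).

Let $y$ be a local operator for which $t\mapsto\tau_t(y)$ is norm smooth, with derivative $\dot y$ at $t=0$. The vectors $\pi(y)\Omega$ form a dense translation invariant subspace of $\D(P)$, hence a core for $P$. For large $n$ we have $H_ny\xi_n=-i\dot y\xi_n$. So
\[
\langle H_ny\xi_n|y\xi_n\rangle\to\langle P\pi(y)\Omega|\pi(y)\Omega\rangle,\qquad \|(H_n+1)y\xi_n\|\to\|(P+1)\pi(y)\Omega\| .
\]
The spectral measures of $T(f)$ in the vectors $y\xi_n$ converge in total variation to its spectral measure in $\pi(y)\Omega$. Their second moments are bounded by \eqref{opbound}. Therefore the first moments converge, and \eqref{opbound} holds for $P$ on the core. It follows that $\D(P)\subset\D(T(f))$, and (c) gives \eqref{H}.
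\end{proof}

\begin{lm}\label{ergodic}
If $\A$ has a ground state of density $1$, then it has an ergodic one.
\end{lm}

\begin{proof}
Let $\mathcal S$ be the set of ground states of density $1$. The defining conditions pass to direct sums, and to subrepresentations generated by a translation invariant vector. So $\mathcal S$ is convex, and it is a face of the set of translation invariant states. By lemma \ref{limit}, it is compact for the metrizable topology of local norm convergence. An extreme point of $\mathcal S$ is thus an extremal invariant state. Translations act asymptotically abelianly by locality, so such a state has a unique invariant vector \cite[theorem 4.3.17]{BR87}.
\end{proof}

\subsection{Stretching an interval}

Let $I$ be an interval and let $y=y^*\in\A(I^c)$. For a strictly positive vector field $g$ on $S^1$, define
\[
\ell(g)=\int_I\frac{d\theta}g,\qquad m(g)=\inf\spec\big(\widehat T(g)+y\big).
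\]

\begin{pp}\label{stretch}
Suppose that $\A$ has no ground state of density $1$. There is a constant $C$, depending only on $\A$, with the following property. If $g_0,g_1$ agree outside a compact subset of $I$ and $\ell(g_0)\leq\ell(g_1)$, then
\[
m(g_0)\leq m(g_1)+\frac C{\ell(g_0)} .
\]
\end{pp}

The point is that $C$ does not depend on $y$.

\begin{proof}
Step 1. Let $\mathcal G$ be the set of strictly positive vector fields that agree with $g_0$ outside a compact subset of $I$. On $\mathcal G$ the length $\ell$ takes every positive value. Two elements of $\mathcal G$ of equal length are conjugate by a diffeomorphism $\gamma$ supported in $I$, and $U(\gamma)$ commutes with $y$. By \eqref{cov},
\[
m(g)=\fm(\ell(g))\qquad(g\in\mathcal G)
\]
for a function $\fm$ on $(0,\infty)$. This function is continuous. Indeed, for $0\neq f\geq0$ supported in $I$ and $s$ near $0$, the function $s\mapsto\inf\spec(T(g+sf)+y)$ is concave, and $s\mapsto\ell(g+sf)$ is strictly decreasing.

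Given $g\in\mathcal G$ of length $\ell$, choose the coordinate $x:I\to(-\ell/2,\ell/2)$ in which $g=\partial_x$. It extends to a diffeomorphism of $S^1$, and so identifies $\A(I)$ with the algebra $\A(-\ell/2,\ell/2)$ of the line. Let $f>-1$ be compactly supported in $(-\ell/2,\ell/2)$, and write $T(f)$ for the stress tensor of the line under this identification. By \eqref{transf} and the computation leading to \eqref{cov},
\begin{equation}\label{perturb}
\widehat T(g+f)=\widehat T(g)+T(f)+\frac c{48\pi}\int\frac{f'^2}{1+f}\,dx,\qquad \ell(g+f)=\ell-\int\frac f{1+f}\,dx .
\end{equation}

Step 2. There is a constant $C_0$, depending only on $c$, such that
\begin{equation}\label{mono}
\fm(\ell)\geq\fm(R)-C_0/R\qquad(R/2\leq\ell\leq R).
\end{equation}
To see this, fix $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac38,\frac38]$. Take $g$ of length $R$, and $f(x)=s\chi(x/R)^2$ with $0\leq s\leq2$. The lengths $\ell(g+f)$ cover $[R/2,R]$. By \eqref{qei} and dilation covariance, $T(f)\geq-C_0/R$. So \eqref{mono} follows from \eqref{perturb}.

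Step 3. By summing over dyadic scales, it suffices to bound $R(\fm(R)-\fm(R'))$ from above for $R\leq R'\leq2R$, uniformly in $I,y,g_0$. Suppose there is no such bound. Then for each integer $n$ with $n^2>C_0$ we can choose $I,y,g_0,R,R'$ with
\[
\fm(R)-\fm(R')>2n^2/R .
\]
Let $\ell_*$ minimize the function
\[
\fm(\ell)+\frac{n^2}{3R-\ell}\qquad(R/2\leq\ell<3R).
\]
Its value at $R'$ is less than $\fm(R)-n^2/R$. By \eqref{mono}, this forces $\ell_*>R$.

Multiplying $g_0$ and $y$ by $t>0$ multiplies energies by $t$ and lengths by $1/t$, which leaves the problem unchanged. We may therefore assume $3R-\ell_*=n$. Then $\ell_*>R>n/2$. For $|b|<n/4$, the point $\ell_*-b$ lies in $[R/2,3R)$, and minimality gives
\begin{equation}\label{support}
\fm(\ell_*-b)-\fm(\ell_*)\geq n-\frac{n^2}{n+b}=\frac{nb}{n+b} .
\end{equation}

Choose $g\in\mathcal G$ of length $\ell_*$, and put
\[
H_n=\widehat T(g)+y-\fm(\ell_*).
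\]
This operator is non-negative, has domain $\D(L_0)$ and has compact resolvent. So its kernel contains a unit vector $\xi_n$. We check the hypotheses of lemma \ref{limit} in the coordinate of step 1, with $\ell_n=\ell_*/2$.

The group $e^{itT(g)}$ translates operators as long as they stay inside $I$. Such operators commute with $y$, so by Trotter's formula $e^{itH_n}$ acts on them in the same way. This is (a), and (b) is clear. For fixed $f$, put $b=\int f/(1+f)$. By \eqref{perturb} and \eqref{support}, for large $n$,
\[
H_n+T(f)\geq\frac{nb}{n+b}-\frac c{48\pi}\int\frac{f'^2}{1+f}=E_1(f)-o(1).
\]
This is (c). Lemma \ref{limit} now produces a ground state of density $1$, a contradiction.
\end{proof}

\subsection{A criterion for complete rationality}

\begin{thm}\label{rational}
If $\A$ is strongly additive and not completely rational, then it has an ergodic ground state of density $1$.
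\end{thm}

\begin{proof}
By lemma \ref{ergodic}, it suffices to assume that there is no ground state of density $1$ and to prove complete rationality. Divide $S^1$ into consecutive intervals $I_1,\dots,I_4$, and put
\[
N=\A(I_1)\vee\A(I_3),\qquad M=\big(\A(I_2)\vee\A(I_4)\big)' .
\]
These are factors by the split property, and $N'\cap M=\mathbb C$ by strong additivity. Choose intervals $\widetilde I_1,\widetilde I_3$ with disjoint closures such that $I_k\ssub\widetilde I_k$, and put $\widetilde N=\A(\widetilde I_1)\vee\A(\widetilde I_3)$. Let $\chi:S^1\to[0,1]$ be smooth, supported in $\widetilde I_1\cup\widetilde I_3$, and equal to $1$ near $\overline{I_1\cup I_3}$.

Step 1. We find a constant $C$ such that
\begin{equation}\label{key}
\inf\spec(L_0+y)\leq\langle yu\Omega|u\Omega\rangle+C
\end{equation}
for all self-adjoint $y\in M$ and all unitaries $u\in\widetilde N'$.

Let $g_\varepsilon=(\chi+\varepsilon(1-\chi))^2$. Since $y$ commutes with $\A(I_2)$ and $\A(I_4)$, we can apply proposition \ref{stretch} twice, changing the constant vector field $1$ into $g_\varepsilon$ first on $I_2$ and then on $I_4$. Also $\int g_\varepsilon'^2/g_\varepsilon\leq4\int\chi'^2$. So there is a constant $C$, independent of $y$ and $\varepsilon$, with
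\[
\inf\spec(L_0+y)\leq\langle(T(g_\varepsilon)+y)\xi|\xi\rangle+C
\]
for every smooth unit vector $\xi$. Let $\varepsilon\to0$, so that $g_\varepsilon\to\chi^2$. Smooth vectors are a core for $T(\chi^2)$, so the resulting inequality holds for all unit vectors in $\D(T(\chi^2))$. As $T(\chi^2)$ is affiliated with $\widetilde N$, the vector $u\Omega$ lies in this domain, and $T(\chi^2)$ has the same mean in $u\Omega$ as in $\Omega$. This proves \eqref{key}.

Step 2. Let $p_k\in M$ be projections decreasing to $0$, and let $\Lambda>0$. The sequence $p_k$ tends to $0$ uniformly on the compact set of unit vectors with $\|L_0^{1/2}\xi\|^2\leq\Lambda$. Hence $\inf\spec(L_0-\Lambda p_k)\to0$. Taking $y=-\Lambda p_k$ in \eqref{key} gives
\[
\limsup_k\,\sup_u\,\langle p_ku\Omega|u\Omega\rangle\leq C/\Lambda .
\]
Since $\Lambda$ is arbitrary, this upper limit is $0$.

Step 3. The factor $\widetilde N'$ is injective, so it is generated by an increasing sequence of finite dimensional algebras \cite{Con76}. Average over their unitary groups and take a limit along an ultrafilter. This gives a conditional expectation $\mathcal E:B(\Hi_0)\to\widetilde N$, which is a pointwise weak limit of convex combinations of the maps $\Ad u^*$. By step 2, $\omega_0\circ\mathcal E$ is countably additive on the projections of $M$, hence normal on $M$. As $\omega_0$ is faithful on $\widetilde N$, the map $\mathcal E|_M$ is normal.

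The algebra $M$ commutes with the algebras of the four intervals making up $\widetilde I_k\setminus\overline{I_k}$, $k=1,3$. These lie in $\widetilde N$, so $\mathcal E(M)$ commutes with them too. By strong additivity and Haag duality, the commutant in $\A(\widetilde I_k)$ of the two algebras it contains is $\A(I_k)$. Since $\widetilde N\simeq\A(\widetilde I_1)\otimes\A(\widetilde I_3)$, we conclude that $\mathcal E(M)\subset N$. So $\mathcal E$ restricts to a normal conditional expectation $M\to N$. It is faithful, because its support lies in $N'\cap M$.

Step 4. Exchanging $(I_1,I_3)$ with $(I_2,I_4)$ gives a faithful normal conditional expectation $N'\to M'$. The inverse $\mathcal E^{-1}$ of $\mathcal E|_M$ is a faithful normal semifinite operator valued weight $N'\to M'$. Since the relative commutant is trivial, any two such weights are proportional \cite{Haa79}. So $\mathcal E^{-1}(1)<\infty$, and this number is the index $[M:N]$ \cite{Kos86}.
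\end{proof}

\section{The conformal net of a ground state}

In this chapter $\omega$ is an ergodic ground state of density $\lambda\geq0$, with GNS data $(\pi,\Hi,\Omega,P)$. We do not assume strong additivity until the last section.

\subsection{Half-line algebras}

Let $\M_a$ be the von Neumann algebra generated by the $\pi(\A(I))$ with $I\subset(a,\infty)$ bounded. By additivity and $P\geq0$, the Reeh--Schlieder argument shows that $\Omega$ is cyclic for each $\pi(\A(I))$. So $\Omega$ is cyclic and separating for $\M_0$, it is cyclic for $\M_0\cap\M_1'$, and $e^{itP}\M_0e^{-itP}=\M_t$. By \cite[corollary 1.9]{GLW98}, these conditions imply that there is a strongly additive M\"obius net $\B$ on $\Hi$, with vacuum $\Omega$ and translation generator $P$, such that
\[
\B(a,\infty)=\M_a,\qquad\B(a,b)=\M_a\cap\M_b'\supset\pi(\A(a,b)).
\]
If $\omega=\omega_0$, then $\B=\A^d$. For the rest of this chapter, $U$, $L_0$ and $\Hi^\infty$ refer to the M\"obius representation of $\B$, and $\omega$ also denotes the vacuum state of $\B$.

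Let $H(I)$ be the closure of $\{y\Omega:y=y^*\in\B(I)\}$. By locality, $\Imag\langle H(I)|H(I^c)\rangle=0$. The M\"obius representation decomposes according to lowest weights as
\[
\Omega^\perp=\bigoplus_{n\geq1}L^2\Big(\R_+,\frac{p^{2n-1}dp}{4\pi^2}\Big)\otimes\K_n ,
\]
where $P$ acts by multiplication by $p$. For $v\in\K_n$ and $f\in\mathscr T_n$, put $v(f)=\widehat f|_{p>0}\otimes v$. This map is M\"obius covariant, and it vanishes on polynomials of degree at most $2n-2$. By the Bisognano--Wichmann theorem, $\K_n$ has a real form $\K_n^\R$ such that $v(f)\in H(I)$ whenever $v\in\K_n^\R$ and $\supp f\subset I$. See \cite[section 2]{GLW98} and \cite[appendix B]{CKLW18}. All this holds for any M\"obius net, and so does the next lemma.

\begin{lm}\label{onepart}
Let $\Phi:C_c^\infty(\R)\to\Omega^\perp$ be continuous, linear and translation covariant, with $\Phi(f)\in H(I)$ when $\supp f\subset I$. Suppose that $\|\Phi(f)\|^2=\int_0^\infty|\widehat f|^2\rho\,dp$ for a polynomial $\rho$ of degree $2N-1$. Then there are vectors $v_{n,k}\in\K_n^\R$ with
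\[
\Phi(f)=\sum_{n+k\leq N}v_{n,k}(f^{(k)}),\qquad 4\pi^2\rho(p)=\sum_np^{2n-1}\Big\|\sum_k(-ip)^kv_{n,k}\Big\|^2 .
\]
\end{lm}

\begin{proof}
Fix a unit vector $v\in\K_n^\R$. For $f,g\in C_c^\infty(\R)$, the form $\Imag\langle\Phi(f)|v(g)\rangle$ is translation invariant and vanishes when the supports are disjoint. So it equals $\int g\,q(\partial)f$ for a real polynomial $q$.

Let $g$ be a polynomial of degree at most $2n-2$, and let $\supp f\subset I$ with $I$ bounded. Write $g=g_1+g_2$, with $g_1$ compactly supported and $g_2\in\mathscr T_n$ supported in $I^c$. Then $v(g_1)=-v(g_2)\in H(I^c)$, and therefore $\int g\,q(\partial)f=0$. Hence $q(\partial)$ is divisible by $\partial^{2n-1}$.

Now $\Imag\langle v(h)|v(g)\rangle$ is a non-zero multiple of $\int g\,h^{(2n-1)}$, and the vectors $v(g)$ with $g\in C_c^\infty(\R)$ are dense in $L^2\otimes v$. So the component of $\Phi(f)$ in $L^2\otimes v$ is $v(r_v(\partial)f)$ for a real polynomial $r_v$. Let $v$ run through orthonormal bases of all the $\K_n^\R$. Parseval's identity gives
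\[
4\pi^2\rho(p)=\sum_n\sum_vp^{2n-1}|r_v(-ip)|^2 .
\]
So $r_v=0$ for $n>N$, $\deg r_v\leq N-n$ otherwise, and the coefficients of the $r_v$ are square summable. They define the vectors $v_{n,k}$.
\end{proof}

\subsection{Decomposition of the stress tensor}

By \eqref{density} and ergodicity, $\Phi(f)=T(f)\Omega-\lambda(\int f)\Omega$ is orthogonal to $\ker P$. Since $P\geq0$, the two-point function of $\Phi$ is determined by its imaginary part. We read that off from \eqref{vir} and \eqref{density}, and obtain
\begin{equation}\label{twopt}
\|\Phi(f)\|^2=\int_0^\infty|\widehat f|^2\Big(\frac\lambda\pi p+\frac c{48\pi^2}p^3\Big)dp .
\end{equation}
Lemma \ref{onepart} applies with $N=2$. It gives $v_S\in\K_2^\R$ and $v_J,v_K\in\K_1^\R$ such that
\begin{gather}
T(f)\Omega=v_S(f)-v_K(f')+v_J(f)+\lambda\Big(\int f\Big)\Omega,\label{vecdec}\\
\|v_J\|^2=4\pi\lambda,\qquad \|v_S\|^2+\|v_K\|^2=c/12 .\label{norms}
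\end{gather}

\begin{pp}\label{decomp}
The net $\B$ has fields $S,J,K$ of weights $2,1,1$, whose values on $\Omega$ are $v_S(f),v_J(f),v_K(f)$. For $f\in C_c^\infty(\R)$, the operator $T(f)$ is the closure of
\begin{equation}\label{opdec}
S(f)-K(f')+J(f)+\lambda\int f .
\end{equation}
\end{pp}

\begin{proof}
We have $\D(L_0)\subset\D(P)\subset\D(T(f))$, and $\D(L_0)$ is M\"obius invariant. For an interval $I\subset S^1$, let $\X(I)$ be the real span of $1$ and the operators $U(g)T(f)U(g)^*$ with $g(\supp f)\subset I$, restricted to $\D(L_0)$. Each $A\in\X(I)$ is symmetric, $A(L_0+1)^{-1}$ is bounded, and $A\Omega\in H(I)$. Each generator is affiliated with $\B(I)$, so
\begin{equation}\label{determ}
Ay\Omega=yA\Omega\qquad\big(y\in\B(I^c),\ y\Omega\in\Hi^\infty\big).
\end{equation}
The vectors $y\Omega$ occurring here form a core for $L_0$ \cite[lemma 7.2]{CKLW18}. Hence $A\in\X(I)$ is determined by $A\Omega$.

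Let $I$ be bounded and $\supp f\subset I$. We show that $v_S(f),v_J(f),v_K(f)\in\X(I)\Omega$. Let $D_\sigma$ implement the dilation $x\mapsto\sigma x$, and put
\[
T_\sigma(f)=D_\sigma^*\,T\big(\sigma f(\cdot/\sigma)\big)\,D_\sigma\in\X(I).
\]
By \eqref{vecdec},
\begin{equation}\label{dilated}
T_\sigma(f)\Omega=v_S(f)-v_K(f')+\sigma v_J(f)+\sigma^2\lambda\Big(\int f\Big)\Omega .
\end{equation}
So $v_J(f)$ and $v_S(f)-v_K(f')$ lie in $\X(I)\Omega$. Next choose $x_0\notin\overline I$, and use the latter fact in the coordinate $-1/(x-x_0)$. In that coordinate the derivative of the vector field $f$ is the function $f'-2f/(x-x_0)$. By M\"obius covariance,
\[
v_S(f)-v_K\Big(f'-\frac{2f}{x-x_0}\Big)\in\X(I)\Omega .
\]
Subtracting gives $v_K(f/(x-x_0))\in\X(I)\Omega$. As $f$ is arbitrary, the claim follows.

Define $S(f),J(f),K(f)$ to be the unique elements of $\X(I)$ with these values on $\Omega$. Extend the definition to all intervals by M\"obius transformations, and to all test functions by partitions of unity. Uniqueness gives linearity, condition (ii) of definition \ref{field}, and the equality of $T(f)$ with \eqref{opdec} on $\D(L_0)$. Condition (i) follows from \eqref{determ} and the closed graph theorem.

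By (i) and (ii), these operators and their sums are essentially self-adjoint on every core for $L_0$. This proves the statement about $T(f)$. For (iii), let $A\in\X(I)$ be one of the smeared fields. The operator $A_0:y\Omega\mapsto yA\Omega$, defined for all $y\in\B(I^c)$, is symmetric because $A\Omega\in H(I)$. It commutes with $\B(I^c)$, and by \eqref{determ} it extends the restriction of $A$ to a core. So $\overline A=\overline{A_0}$ is affiliated with $\B(I^c)'=\B(I)$.
\end{proof}

\begin{pp}\label{zero}
We have $J(1)=0$ and $S(1)=P$. Consequently $\B$ is a conformal net with stress tensor $S$, and $c=c_\B+12\|v_K\|^2$.
\end{pp}

\begin{proof}
Let $I\ssub I_1$ be bounded, and let $f\in C_c^\infty(\R)$ equal $1$ near $\overline{I_1}$. Put $\alpha_t=\Ad e^{itT(f)}$. It moves the algebras $\M_a$ according to the flow of $f$. So $\alpha_t(\B(I))=\B(I+t)\subset\B(I_1)$ for small $t$.

Since $v_S(1)=v_J(1)=0$, equation \eqref{vecdec} shows that $T(f)\Omega\in H(I_1^c)$. Hence $\Imag\langle T(f)\Omega|y\Omega\rangle=0$ for all self-adjoint $y\in\B(I_1)$. Up to a constant factor, this number is the derivative of $\omega(\alpha_t(y))$ at $t=0$. It follows that $\omega\circ\alpha_t=\omega$ on $\B(I)$ for small $t$.

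The map $y\Omega\mapsto\alpha_t(y)\Omega$ is therefore isometric on $\B(I)\Omega$. It agrees with $e^{itP}$ on the dense subspace $\pi(\A(I))\Omega$, hence on all of $\B(I)\Omega$. Differentiating at $t=0$ gives
\[
T(f)y\Omega-yT(f)\Omega=Py\Omega\qquad\big(y\in\B(I),\ y\Omega\in\Hi^\infty\big).
\]
Conjugating by dilations gives the same identity for every $T_\sigma(f)$. By \eqref{dilated}, $T_\sigma(f)$ is a polynomial in $\sigma$, and we may compare coefficients. The operators $K(f')$, $J(1-f)$ and $S(1-f)$ commute with $y$, and $J(1),S(1)$ annihilate $\Omega$. We conclude that $J(1)y\Omega=0$ and $S(1)y\Omega=Py\Omega$.

These vectors form a core for $L_0$, so $J(1)=0$ and $S(1)=P$. Now apply proposition \ref{fields}(a). The two-point function of $S$ gives $c_\B=12\|v_S\|^2$, and \eqref{norms} gives the last formula.
\end{proof}

\subsection{Returning to the vacuum}

Put $T_0(f)=S(f)-K(f')$ and $q=K(1)$.

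\begin{pp}\label{untwist}
There is a realization $\iota$ of $\A$ in $\B$ with $\iota(T(f))=T_0(f)$, and $q$ vanishes on $\Hi_1=\overline{\iota(\mathfrak A)\Omega}$. If $\lambda=0$, one can take $\iota=\pi$. If $\lambda>0$, then $\B=\U\otimes\C$ for a strongly additive conformal net $\C$.
\end{pp}

\begin{proof}
Step 1. If $\lambda=0$, then $J=0$ by \eqref{norms}, and we put $\iota=\pi$.

If $\lambda>0$, write $\lambda=\pi a^2$. By \eqref{norms}, $j=J/2\pi a$ is a normalized current, and $j(1)=0$ by proposition \ref{zero}. So proposition \ref{fields}(c) gives $\B=\U\otimes\C$. Put $\iota=(\beta_{-a}\otimes\mathrm{id})\circ\pi$. By \eqref{shift}, $\beta_{-a}\otimes\mathrm{id}$ sends $S(f)+J(f)+\lambda\int f$ to $S(f)$. It fixes $K(f')$. Indeed, since $j$ has no zero mode, $[j(\varphi),K(f')]$ is a scalar multiple of $\int\varphi'f'$, which vanishes when $\varphi'$ is constant on $\supp f$.

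In both cases, $\iota$ intertwines translations and $\iota(T(f))=T_0(f)$.

Step 2. Let $G=S(x)$ be the dilation generator of $\B$. By proposition \ref{fields}(b), the group
\[
\widetilde D(t)=e^{it(G-q)}=e^{itG}e^{-itq}
\]
fixes $\Omega$ and moves the algebras $\B(I)$ by dilations. Let $I\ssub I_1$ be bounded, and let $f\in C_c^\infty(\R)$ equal $x$ near $\overline{I_1}$. Then
\[
(G-q)-T_0(f)=S(x-f)-K(1-f')
\]
is affiliated with $\B(I_1^c)$. By Trotter's formula, $e^{itT_0(f)}$ and $\widetilde D(t)$ have the same adjoint action on $\B(I)$ for small $t$. On $\A(I)$, the group $e^{itT(f)}$ implements the dilations $\delta_t$ of $\A$ for small $t$. By the group property,
\[
\iota\circ\delta_t=\Ad\widetilde D(t)\circ\iota\qquad(t\in\R).
\]
So the locally normal state $\omega\circ\iota$ is dilation invariant. For a local operator $y$, we have $\delta_t(y)\to\omega_0(y)$ weakly as $t\to-\infty$, because all limit points lie in $\bigcap_{I\ni0}\A(I)=\mathbb C$. Hence $\omega\circ\iota=\omega_0$. The restriction of $\iota$ to $\Hi_1$ is thus the vacuum representation of $\A$, with dilation group $\widetilde D$.

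Step 3. Let $y\in\iota(\A(I))$ with $I\subset\R_+$ bounded. The Bisognano--Wichmann theorem, applied to $\B$ and to $\A$, gives
\[
\|e^{-\pi G}y\Omega\|=\|y^*\Omega\|=\|e^{-\pi(G-q)}y\Omega\| .
\]
The vectors $\eta=e^{-\pi(G-q)}y\Omega$ form a dense subspace of $\Hi_1$. Since $G$ and $q$ commute strongly, the identity says $\|e^{-\pi q}\eta\|=\|\eta\|$. So $e^{-\pi q}$ is defined and isometric on $\Hi_1$. Using $\R_-$ instead, so is $e^{\pi q}$. Then
\[
\|(e^{\pi q}-e^{-\pi q})\eta\|^2=\|\eta\|^2-2\|\eta\|^2+\|\eta\|^2=0\qquad(\eta\in\Hi_1),
\]
so $q$ vanishes on $\Hi_1$. As $\Omega$ separates the local algebras of $\B$, it follows that $\iota\circ\delta_t=\Ad e^{itG}\circ\iota$. Thus $\iota$ is a realization.
\end{proof}

\subsection{The dual net and the inductive step}

\begin{proof}[Proof of theorem \ref{thmB}]
Take $\omega=\omega_0$, so that $\B=\A^d$, $\iota=\mathrm{id}$ and $\Hi_1=\Hi$. By proposition \ref{zero}, $\A^d$ is a strongly additive conformal net. By proposition \ref{untwist}, $T(f)=S(f)-K(f')$ and $K(1)=0$.

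Suppose $K=0$. For bounded $I$, the modular group of $\B(I)$ is $\Ad e^{itS(f)}$ for a compactly supported vector field $f$ whose flow preserves $I$. Since $S(f)=T(f)$, this group preserves $\A(I)$. As $\Omega$ is cyclic for $\A(I)$, Takesaki's theorem \cite{Tak72} gives $\A(I)=\B(I)$. So $\A$ is strongly additive.

If $\A$ is not strongly additive, we thus have $K=\kappa j$ with $\kappa=\|v_K\|>0$ and $j$ a normalized current without zero mode. Propositions \ref{fields}(c) and \ref{zero} finish the proof.
\end{proof}

\begin{thm}\label{step}
Let $\A$ be strongly additive and not completely rational. Then $\A$ has a conformal realization in $\U\otimes\C$, where $\C$ is a strongly additive conformal net of central charge $c-1$.
\end{thm}

\begin{proof}
By theorem \ref{rational}, $\A$ has an ergodic ground state of density $1$. Proposition \ref{untwist} gives a realization $\iota$ in $\B=\U\otimes\C$. We must show that it is conformal.

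Let $e$ be the projection onto $\Hi_1$, and identify $\Hi_1$ with $\Hi_0$. Let $\N_a\subset\M_a$ be generated by the $\iota(\A(I))$ with $I\subset(a,\infty)$. Since $\iota$ intertwines translations and dilations, $\N_a$ is invariant under the modular group of $\M_a$. By Takesaki's theorem, $e\M_ae=\N_ae=\A(a,\infty)$.

Now let $y\in\B(a,b)$. Then $eye$ lies in $\A(a,\infty)$ and commutes with $\N_be=\A(b,\infty)$. By strong additivity, $eye\in\A(a,b)$. So for every bounded $I$, the projection $e$ implements a vacuum preserving conditional expectation $\B(I)\to\iota(\A(I))$. By Takesaki's theorem again, $e$ commutes with the modular group of $\B(I)$, and this group restricts on $\Hi_1$ to the modular group of $\A(I)$.

These modular groups generate the two M\"obius representations. Hence $\Hi_1$ is invariant under $U$, and $U$ restricts to the M\"obius representation of $\A$. It follows that $\iota$ intertwines the M\"obius actions on bounded intervals, and therefore extends to a covariant subnet on $S^1$. Finally, in the vacuum representation of $\A$, the vector $T(f)\Omega$ belongs to the component of lowest weight $2$. As it equals $v_S(f)-v_K(f')$, we get $v_K=0$. So $\iota(T(f))=S(f)$ and $c_\B=c$.
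\end{proof}

\section{Epilogue}

\subsection{Proof of the structure theorem}

\begin{proof}[Proof of theorem \ref{thmA}]
Suppose first that $\A$ is strongly additive. If it is completely rational, take $r=0$ and $\Ra=\A$. Otherwise theorem \ref{step} gives a conformal realization in $\U\otimes\C$, where $\C$ is strongly additive and $c_\C=c-1$. Repeat the argument with $\C$. Central charges are non-negative, so after at most $\lfloor c\rfloor$ steps we reach a completely rational net $\Ra$. The composite is a conformal realization of $\A$ in $\U^{\otimes r}\otimes\Ra$ with $r\geq1$.

If $\A$ is not strongly additive, theorem \ref{thmB} realizes it in $\U\otimes\C$ with $\kappa>0$. Apply the previous paragraph to $\C$ and compose.
\end{proof}

\subsection{Application to central charges and sectors}

\begin{proof}[Proof of corollary \ref{corC}]
The net $\U$ is a conformal subnet of any rank one even lattice net, and these are completely rational \cite{BMT88,DX06}. So the first assertion follows from theorem \ref{thmA}(b).

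For the second, it suffices to know that $c_\Ra$ is rational. The permutation orbifold $(\Ra\otimes\Ra)^{\mathbb Z_2}$ is completely rational \cite{Lon03}, and for non-trivial $\Ra$ it has an irreducible sector of lowest weight $c_\Ra/16$ \cite[section 6]{LX04}. By \cite{GL96,KLM01}, $e^{2\pi ic_\Ra/16}$ is a twist in a modular tensor category. It is therefore a root of unity \cite{Vaf88}.
\end{proof}

\begin{proof}[Proof of corollary \ref{corD}]
Take $\iota$ and $\B$ as in theorem \ref{thmA}, with $r\geq1$. For an interval $I\subset S^1$, choose a branch $\theta:I\to\R$ of the angle. By diffeomorphism covariance it identifies $\A(I)$ and $\B(I)$ with the algebras of the bounded interval $\theta(I)$. So $\iota$ gives a homomorphism $\iota_I:\A(I)\to\B(I)$. This does not depend on the branch, because $\iota$ commutes with translations. Hence the $\iota_I$ are compatible on all of $S^1$. By \eqref{transf}, they satisfy $\iota_I(T_\A(f))=T_\B(f)-\kappa j(f')$ in the angle normalization.

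Compose them with the representation of $\B$ in which the first copy of $\U$ has charge $s\in\R$ and the other factors are in the vacuum. Summing over a partition of unity gives $L_0^\A-c/24=L_0^\B-c_\B/24$. That is,
\[
L_0^\A=L_0^\B+\kappa^2/2 .
\]
The lowest eigenvalue is $(s^2+\kappa^2)/2$, and it is simple. By Trotter's formula, its eigenprojection belongs to the von Neumann algebra generated by this representation of $\A$. So the eigenvector generates an irreducible subrepresentation with that lowest weight.
\end{proof}

\begin{rem}
A non-trivial conformal net has central charge at least $1/2$. So if $\A$ is not completely rational and $c<3/2$, then $r=1$ and $\Ra$ is trivial. For $1<c<3/2$ this means that $\A^d=\U$ and $12\kappa^2=c-1$.
\end{rem}

\subsection{Application to unitary VOAs}

\begin{proof}[Proof of corollary \ref{corE}]
Apply theorem \ref{thmA} to the net $\A$ of $V$. By \cite{HT25,HT26a,HT26b}, $\Ra$ is the net of a simple unitary strongly local VOA $W$. Then $\B$ is the net of $V_\B=M(1)^{\otimes r}\otimes W$ \cite[chapter 8]{CKLW18}. We regard $\Hi_0$ as the subspace $\overline{\iota(\mathfrak A)\Omega}$ of the vacuum space of $\B$.

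Transport the vertex operators of both VOAs to the line by the Cayley transform. Write $a(x)$ for the resulting field of $a$, so that $(L_{-1}a)(x)=\partial a(x)$. The Cayley transform is a M\"obius transformation, so the operator product expansion keeps its form:
\begin{equation}\label{ope}
a(z)b(w)\Omega=\sum_k(z-w)^{-k-1}(a_{(k)}b)(w)\Omega .
\end{equation}
The left side is a holomorphic Hilbert space valued function of distinct points $z,w$ of the upper half-plane, and the series converges for $z$ near $w$. Its boundary value is the product of the smeared fields applied to $\Omega$. Note that $a(\cdot)\Omega$ determines $a$.

Let $a\in V$ be quasi-primary of weight $N\geq1$, with Hermitian field. Lemma \ref{onepart}, for the net $\B$, applies to $\Phi(f)=a(f)\Omega$, with $\rho$ a multiple of $p^{2N-1}$. Only terms with $n+k=N$ can occur. So there is a unique $\phi(a)\in V_\B$, of weight $N$ and with Hermitian field, such that
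\[
a(f)\Omega=\phi(a)(f)\Omega .
\]
The vacuum, these vectors $a$ and their derivatives span $V$. So this identity defines an injective grading-preserving linear map $\phi:V\to V_\B$.

Let $a,b\in V$ have Hermitian fields, and let $f,g$ be supported in disjoint bounded intervals. Let $y\in\B(I)$, where $I$ is disjoint from both. The closed symmetric operator $\iota(\overline{a(f)})$ commutes with $y$, and so
\[
\langle a(f)b(g)\Omega|y\Omega\rangle=\langle b(g)\Omega|y\,a(f)\Omega\rangle .
\]
The same formula holds for $\phi(a)$ and $\phi(b)$, with the same right side. By the Reeh--Schlieder theorem, $a(f)b(g)\Omega=\phi(a)(f)\phi(b)(g)\Omega$. The two holomorphic functions in \eqref{ope} thus have the same boundary value on an open set, and must coincide. Comparing coefficients gives $\phi(a_{(k)}b)=\phi(a)_{(k)}\phi(b)$.

We have $\nu(x)=-2\pi T(x)$ and $\alpha(x)=2\pi i\,j(x)$, for a suitable choice of the sign of $\alpha$. So the formula for $\iota(T_\A)$ gives the one for $\phi(\nu)$. If $\A$ is strongly additive, then $\iota$ is conformal, and $\phi$ is the inclusion of the spaces of finite energy vectors.
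\end{proof}

\begin{rem}
Theorem \ref{thmA} does not describe the image of $\iota$. In the known examples it is cut out by a group of automorphisms and by screening operators, and it would be interesting to know whether this is always so. We also make no claim that $\Ra$ is unique. In corollary \ref{corE}, the rationality of $W$ is that of its net; we have not addressed its $C_2$-cofiniteness.
\end{rem}

\end{document}
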